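\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fp}{\mathbb{F}_p}

\begin{document}

\title{Residual nilpotence of random few-relator groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A group is residually torsion-free nilpotent if its torsion-free nilpotent quotients separate its elements. Let $G$ be a group with $n$ generators and $m$ long random relators. We prove that if $m\leq n-2$, then with probability tending to one $G$ embeds in a free pro-$p$ group. Hence $G$ is residually torsion-free nilpotent, bi-orderable, and residually finite-$q$ for every prime $q$. These properties were previously known for a subgroup of finite index. The bound on $m$ is sharp for residual torsion-free nilpotence. Furthermore, we prove that the relators defining parafree one-relator groups on $n\geq 3$ generators have annular density $1/\zeta(n)$.
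\end{abstract}

\maketitle

\section{Introduction}

Let $F=F(x_1,\ldots,x_n)$ be a free group of rank $n\geq 2$, and let $B(k)$ be the set of reduced words of length at most $k$. Fix $m\geq 1$. A tuple $r=(r_1,\ldots,r_m)\in F^m$ defines the group
\[G_r=\langle x_1,\ldots,x_n\mid r_1,\ldots,r_m\rangle.\]
A set $S\subseteq F^m$ is \emph{generic} if $|S\cap B(k)^m|/|B(k)|^m\to 1$ as $k\to\infty$, and \emph{negligible} if this ratio tends to $0$. A property holds for \emph{almost all} $r$ if it holds on a generic set. The cyclically reduced words of length $k$ make up a proportion of $B(k)$ that is bounded away from zero. So such a property also holds with probability tending to one when the relators are drawn from these words.

In 1935, Magnus \cite{Magnus} proved that free groups are residually torsion-free nilpotent. It is usually hard to decide whether a given presentation defines a group with this property, even if there is only one relator. Baumslag \cite{Baumslag} constructed one-relator groups that are \emph{parafree} but not free; a parafree group is a residually nilpotent group with the same lower central quotients as a free group. Further families were found by Baumslag and Cleary \cite{BC}. Jaikin-Zapirain and Morales \cite{JM} determined when a graph of groups with cyclic edge groups gives a parafree group. All of these results use the special shape of the presentation.

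For random presentations, the known results concern subgroups of finite index. Sapir and \v{S}pakulov\'a \cite{SS} proved that almost all one-relator groups with $n\geq 3$ are residually finite, and virtually residually finite-$p$ for all large $p$. Kielak, Kropholler and Wilkes \cite{KKW} proved that for $m\leq n-2$ almost all $G_r$ embed in virtually free-by-cyclic groups. Almost all presentations satisfy $C'(1/6)$ after cyclic reduction (see \cite{AO}). By the theorems of Wise \cite{Wise} and Agol \cite{Agol}, almost all $G_r$ are therefore virtually special, and so virtually residually torsion-free nilpotent. A recent preprint \cite{OAI} extends virtual specialness to all hyperbolic one-relator groups. This work leaves the following question open.

\begin{question}\label{question}
Is the group $G_r$ itself residually torsion-free nilpotent for almost all $r$?
\end{question}

For one-relator groups, the weaker question about residual solvability is raised in \cite{KDB}. We answer Question~\ref{question} for all $n$ and $m$.

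\begin{thmx}\label{embedding}
Let $m\leq n-2$. For almost all $r\in F^m$, there is a prime $p$ such that $G_r$ embeds as a dense subgroup in the free pro-$p$ group of rank $n-m$.
\end{thmx}

\begin{thmx}\label{threshold}
The set of $r\in F^m$ for which $G_r$ is residually torsion-free nilpotent is generic if $m\leq n-2$, and negligible if $m\geq n-1$.
\end{thmx}

Our method comes from the work of Snopce and Tanushevski \cite{ST} on the density of test elements. They certify a property of a discrete group in a free pro-$p$ completion, where it is controlled by a Frattini subgroup. They then reach this property by a bounded change of an arbitrary word, and deduce a density bound by counting. We use a Frattini subgroup to certify that $G_r$ injects into its pro-$p$ completion (Proposition~\ref{criterion}). The certificate has two conditions, and we obtain both by local changes in the relators.

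In \cite{ST}, one bounded change for each word gives positive density. To reach density one we need many changes with distinguishable outcomes, as in the following variant of \cite[Lemma~1.2]{ST}.

\begin{lem}\label{counting}
Let $S\subseteq F^m$, and let $\sigma_1,\ldots,\sigma_K:S\to F^m$ be injective maps with pairwise disjoint images. Suppose that each $\sigma_t$ increases the length of each entry by at most $C$. Then, for every $k$,
\[\frac{|S\cap B(k)^m|}{|B(k)|^m}\leq\frac{|B(C)|^m}{K}.\]
\end{lem}
\begin{proof}
The sets $\sigma_t(S\cap B(k)^m)$ are disjoint subsets of $B(k+C)^m$. Hence $K|S\cap B(k)^m|\leq |B(k+C)|^m\leq |B(C)|^m|B(k)|^m$.
\end{proof}

Several other ideas are borrowed. The use of the highest and lowest letters of a relator goes back to Magnus and to Brown \cite{Brown}. It was applied to random relators in \cite{DT}, \cite{SS} and \cite{KKW}, and Brownian convex hulls were brought to the subject in \cite{SS}. Alexander polynomials are used to study the residual nilpotence and orderability of two-generator one-relator groups in \cite{CGW}. The proof of Proposition~\ref{alexander} is modelled on the sieves of Ekedahl \cite{Ekedahl} and Poonen \cite{Poonen}.

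\begin{corx}\label{order}
Let $m\leq n-2$. For almost all $r\in F^m$, the group $G_r$ is bi-orderable and is residually finite-$q$ for every prime $q$.
\end{corx}

The \emph{annular density} of $S\subseteq F$ is the limit, if it exists, of the average of the proportions of $S$ in the spheres of radii $k-1$ and $k$. It was introduced in \cite{KRSS} to remove the effect of the parity of $k$.

\begin{corx}\label{parafree}
\begin{enumerate}[(i)]
\item Let $m\leq n-2$. For almost all $r\in F^m$, the group $G_r$ is parafree if and only if its abelianization is torsion-free.
\item Let $n\geq 3$. The set of $w\in F$ for which $\langle x_1,\ldots,x_n\mid w\rangle$ is parafree has annular density $1/\zeta(n)$.
\end{enumerate}
\end{corx}

For $m\geq n-1$, we do not determine how often $G_r$ is residually nilpotent if torsion is allowed in the quotients.

\section{Preliminaries}

We write $\jmath:G\to\widehat{G}_p$ for the pro-$p$ completion of a group $G$, and $\Phi(H)$ for the Frattini subgroup of a pro-$p$ group $H$. The following facts can be found in \cite[Chapter~7]{RZ}. Closed subgroups of free pro-$p$ groups are free pro-$p$. In a free pro-$p$ group $H$ of finite rank, elements that are linearly independent modulo $\Phi(H)$ form part of a basis. A basis of $H$ freely generates a discrete free group.

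\begin{thm}[Gruenberg \cite{Gruenberg}]\label{gruenberg}
A finitely generated nilpotent group whose torsion subgroup is a $p$-group is residually finite-$p$.
\end{thm}

We identify $\psi\in\R^n$ with the homomorphism $F\to\R$ that sends $x_i$ to the $i$-th coordinate of $\psi$, and we put $\|\psi\|=\max_i|\psi(x_i)|$. For $r\in F^m$, let $E=E(r)$ be the $m\times n$ matrix of exponent sums. Then
\[W(r)=\{\psi\in\R^n\mid E\psi=0\}=\operatorname{Hom}(G_r,\R).\]
If $m\leq n$, the \emph{leading minor} of $E$ is the determinant of its first $m$ columns.

For a reduced word $w$, let $\pi_w:[0,1]\to\R^n$ be the polygonal path of constant speed through the exponent sum vectors of the prefixes of $w$. Let $w$ be uniformly distributed in $B(k)$. Then $|w|/k\to1$ in probability. Given $|w|$, the letters of $w$ form a stationary, irreducible and aperiodic Markov chain. The invariance principle for such chains (see \cite[Section~19]{Billingsley}) gives the following.

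\begin{pro}\label{donsker}
The path $\sqrt{(n-1)/k}\;\pi_w$ converges in distribution to standard Brownian motion in $\R^n$.
\end{pro}

Indeed, the covariance matrix is scalar by symmetry. The expected value of a step, given the previous one, is $1/(2n-1)$ times the previous one, and this gives the variance $1/(n-1)$.

In particular, $E(r)/\sqrt{k}$ converges to a matrix with independent Gaussian entries. So for almost all $r$ the rank of $E(r)$ is $\min(m,n)$, and if $m\leq n$ its leading minor is non-zero.

\begin{pro}\label{corners}
Almost surely, no point of a planar Brownian bridge maximizes two linearly independent linear functionals on the bridge.
\end{pro}
\begin{proof}
The convex hull of planar Brownian motion on a compact time interval almost surely has a $C^1$ boundary \cite{CHM}. So the statement holds for Brownian motion. The bridge on $[0,2/3]$ and the time-reversed bridge on $[1/3,1]$ have laws that are absolutely continuous with respect to that of Brownian motion. A point that violates the statement for the bridge would violate it for one of these two pieces.
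\end{proof}

Cut a reduced word, starting from the left, into consecutive \emph{blocks} of four letters, and ignore the remainder. Put $\lambda=\lceil(\log k)^2\rceil$.

\begin{lem}\label{typical}
With probability tending to one, a uniformly distributed $w\in B(k)$ has the following properties.
\begin{enumerate}[(a)]
\item For every reduced word $u$ of length four, every subword of $w$ of length $\lambda$ contains a block of $w$ equal to $u$.
\item For every $\psi\in\R^n$, the largest and the smallest values of $\psi$ on the prefixes of $w$ differ by at least $k^{1/3}\|\psi\|$.
\end{enumerate}
\end{lem}
\begin{proof}
Condition on $|w|$. Given all the letters before some block, the following block equals $u$ with probability at least $(2n)^{-8}$. Hence (a) fails with probability at most $k(2n)^4(1-(2n)^{-8})^{\lambda/8-2}$, which tends to $0$.

The minimum over $\|\psi\|=1$ of the width of a path in the direction $\psi$ is a continuous function of the path. It is almost surely positive for Brownian motion. So (b) follows from Proposition~\ref{donsker}.
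\end{proof}

\section{Proofs of the theorems}

We begin with the passage from the pro-$p$ completion to the discrete group.

\begin{pro}\label{criterion}
Let $G$ be a finitely generated group, and let $M\unlhd G$ with $G/M\cong\Z^d$. Suppose that $\widehat{G}_p$ is a free pro-$p$ group, and that
\begin{enumerate}[(a)]
\item $M$ is a free group;
\item $V=M/M^p[M,M]$ is a torsion-free module over $R=\Fp[G/M]$.
\end{enumerate}
Then $\jmath:G\to\widehat{G}_p$ is injective.
\end{pro}
\begin{proof}
Let $Q=G/M^p[M,M]$, and let $I$ be the augmentation ideal of the Noetherian domain $R$. Since $G/M$ is finitely presented, $V$ is a finitely generated $R$-module. By (b) and Krull's intersection theorem, $\bigcap_s I^sV=0$. Each $Q/I^sV$ is a finitely generated nilpotent group, and its torsion subgroup is the $p$-group $V/I^sV$. Thus $Q$ is residually finite-$p$ by Theorem~\ref{gruenberg}. In particular, $\ker\jmath\leq M$.

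Let $\overline{M}$ be the closure of $\jmath(M)$. Suppose that $g\in M$ has non-zero image in $V$. Then $g$ survives in a finite $p$-quotient $P$ of $Q$. The induced map $\widehat{G}_p\to P$ sends $\overline{M}$ onto an elementary abelian group, so it kills $\Phi(\overline{M})$. Hence $\jmath(g)\notin\Phi(\overline{M})$. This shows that the map $V\to\overline{M}/\Phi(\overline{M})$ is injective.

Now let $1\neq g\in M$. By (a), $g\in\langle b_1,\ldots,b_s\rangle$ for some distinct members $b_1,\ldots,b_s$ of a basis of $M$. Let $H$ be the closed subgroup generated by $\jmath(b_1),\ldots,\jmath(b_s)$. It is free pro-$p$, being a closed subgroup of $\widehat{G}_p$. Its $s$ generators are linearly independent modulo $\Phi(\overline{M})$, and hence modulo $\Phi(H)\leq\Phi(\overline{M})$. So they form a basis of $H$. Therefore $\jmath$ is injective on $\langle b_1,\ldots,b_s\rangle$, and $\jmath(g)\neq1$.
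\end{proof}

Until the end of the proof of Theorem~\ref{embedding}, we assume that $d=n-m\geq2$. We treat condition (a) first.

\begin{definition}
The letters $x_1^{\pm1},\ldots,x_m^{\pm1}$ are called \emph{pivots}. Given $\chi\in\R^n$, the \emph{height} of the $i$-th letter of a reduced word $a_1\ldots a_\ell$ is
\[\chi(a_1\ldots a_{i-1})+\tfrac12\chi(a_i).\]
We call $\chi\in W(r)$ \emph{sharp} for $r$ if the following holds for every $j$. Among the occurrences of pivots in $r_j$ there is a unique highest one and a unique lowest one, and both are occurrences of $x_j^{\pm1}$.
\end{definition}

\begin{lem}\label{sharp-free}
If some element of $W(r)$ is sharp for $r$, then there is an epimorphism $G_r\to\Z$ with free kernel.
\end{lem}
\begin{proof}
Sharpness is an open condition on the non-zero rational subspace $W(r)$, and it is preserved by positive scaling. So there is a sharp $\chi$ with $\chi(F)=\Z$. Let $X$ be the cover of the presentation complex that corresponds to the kernel of $\chi:G_r\to\Z$. Its vertices are the integers. Give the $x_i$-edge from $t$ to $t+\chi(x_i)$ the height $t+\chi(x_i)/2$.

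A $2$-cell of $X$ that lifts $r_j$ has a highest and a lowest pivot edge. Both are labelled $x_j$, and its boundary crosses each of them exactly once. Call the cell \emph{upper} if its highest pivot edge has positive height, and \emph{lower} otherwise. Assign to an upper cell its highest pivot edge, and to a lower cell its lowest pivot edge. The label and the height of an assigned edge determine the cell, so different cells receive different edges.

List the lower cells by decreasing height of their assigned edges. After them, list the upper cells by increasing height of their assigned edges. Break ties arbitrarily; this is a well-ordering. The other pivot edges of a lower cell are higher than its assigned edge and have non-positive height. The other pivot edges of an upper cell are lower than its assigned edge. In both cases, every other assigned edge on the boundary of a cell belongs to an earlier cell.

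Thus $X$ is built from the graph formed by all the vertices and the unassigned edges by a well-ordered sequence of elementary expansions. Each expansion adds an edge and a $2$-cell that crosses this edge once. So $X$ is homotopy equivalent to a graph, and $\pi_1(X)$ is free.
\end{proof}

\begin{pro}\label{sharp-generic}
For almost all $r$, some element of $W(r)$ is sharp for $r$.
\end{pro}
\begin{proof}
Fix integers $N,K\geq2$, and put $z=x_n$. Suppose that the leading minor of $E(r)$ is non-zero. Then the orthogonal projections onto $W(r)$ of the $n$-th and $(n-1)$-st standard basis vectors are linearly independent. Apply the Gram--Schmidt process to them, in this order, to obtain orthonormal vectors $e_1,e_2\in W(r)$. We have $e_1(z)>0$ and $e_2(z)=0$. Set
\[\chi_t=e_1+\frac{t}{K}e_2\qquad(1\leq t\leq K).\]
These vectors depend only on $E(r)$ and are pairwise linearly independent. They satisfy $\|\chi_t\|\leq2$ and $\chi_t(z)=e_1(z)$. Consider the following conditions on $r$.
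\begin{enumerate}[(i)]
\item The leading minor of $E(r)$ is non-zero, $e_1(z)\geq3/N$, and every $r_j$ involves $z$.
\item Let $t\neq t'$, and let $u$ be a prefix of some $r_j$ at which $\chi_t$ is largest or smallest. Then $r_j$ contains a pivot of $\chi_{t'}$-height greater than $\chi_{t'}(u)+2N+2$, and a pivot of $\chi_{t'}$-height less than $\chi_{t'}(u)-2N-2$.
\end{enumerate}

We first estimate how often these conditions fail. By Proposition~\ref{donsker}, the rescaled paths $\pi_{r_j}$ converge jointly to independent Brownian motions $\beta_1,\ldots,\beta_m$. The vectors $e_1,e_2$ are scale-invariant functions of the endpoints, and they are continuous wherever the leading minor is non-zero. Hence $e_1(z)$ converges in distribution to an almost surely positive random variable. So the upper limit of the probability that (i) fails is at most a number $\delta(N)$ that is independent of $K$ and tends to $0$ as $N\to\infty$.

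Now condition on $\beta_1(1),\ldots,\beta_m(1)$. The limiting vectors $e_1,e_2$ are orthogonal to these endpoints, so $(e_1\cdot\beta_j,\,e_2\cdot\beta_j)$ is a planar Brownian bridge. Let $\psi=\pm\chi_t$ and $\psi'=\pm\chi_{t'}$ with $t\neq t'$. By Proposition~\ref{corners},
\[\min_{s\in[0,1]}\Bigl(\max(\psi\cdot\beta_j)-\psi\cdot\beta_j(s)+\max(\psi'\cdot\beta_j)-\psi'\cdot\beta_j(s)\Bigr)>0\]
almost surely. The left-hand side depends continuously on $\beta_j$, $\psi$ and $\psi'$. Therefore, with probability tending to one, the value of $\psi'$ at every prefix of $r_j$ that maximizes $\psi$ is at least $k^{1/3}$ below the maximum of $\psi'$. By Lemma~\ref{typical}, we may also assume that every prefix ends within $\lambda$ letters of a pivot. Since $\lambda=o(k^{1/3})$, condition (ii) holds for almost all $r$.

Let $S$ be the set of tuples that satisfy (i) and (ii) and have no sharp vector. For $r\in S$, define $\sigma_t(r)$ by making two insertions in each $r_j$. After the first prefix that maximizes $\chi_t$, and after the first prefix that minimizes $\chi_t$, insert respectively
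\[z^{N}x_j^{\varepsilon}z^{-N}x_j^{-\varepsilon}\qquad\text{and}\qquad z^{-N}x_j^{\varepsilon}z^{N}x_j^{-\varepsilon}.\]
In each place, take $\varepsilon=-1$ if the next letter of $r_j$ is $x_j$, and $\varepsilon=1$ otherwise. The two places are different, because $r_j$ involves $z$ and $\chi_t(z)>0$. A maximizing prefix cannot end in $z^{-1}$, and a minimizing prefix cannot end in $z$. So the new word is reduced, and it is longer by $4N+4$. The insertions change neither $E(r)$ nor the heights of the old letters.

Let $\mu^+$ and $\mu^-$ be the extreme values of $\chi_t$ on the prefixes of $r_j$. Since $N\chi_t(z)\geq3$, the first pivot of the first inserted word has $\chi_t$-height at least $\mu^++2$. The first pivot of the second inserted word has height at most $\mu^--2$. All other pivots have heights in $[\mu^--1,\mu^++1]$. Hence $\chi_t$ is sharp for $\sigma_t(r)$. Moreover, the extreme pivots locate the inserted words, so $\sigma_t$ is injective.

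Let $t'\neq t$. A letter inserted after the prefix $u$ has $\chi_{t'}$-height within $2N+2$ of $\chi_{t'}(u)$. By (ii), the highest and the lowest pivots for $\chi_{t'}$ are the same in $\sigma_t(r)$ as in $r$. Since $\chi_{t'}$ is not sharp for $r$, it is not sharp for $\sigma_t(r)$. It follows that $\sigma_1,\ldots,\sigma_K$ have disjoint images.

By Lemma~\ref{counting}, the upper limit of the probability that $r$ has no sharp vector is at most
\[\delta(N)+\frac{|B(4N+4)|^m}{K}.\]
Let $K\to\infty$, and then let $N\to\infty$.
\end{proof}

We turn to condition (b) of Proposition~\ref{criterion}. Suppose that $E(r)$ has rank $m$. Let $p$ be the least prime modulo which $E(r)$ has rank $m$. Let $A\cong\Z^d$ be the abelianization of $G_r$ modulo torsion, and let $R=\Fp[A]$. This Laurent polynomial ring is a unique factorization domain. Note that $p$, $A$ and $R$ depend only on $E(r)$.

We write $\bar{u}$ for the image of $u\in F$ in $A$. Let $J$ be the image over $R$ of the $m\times n$ matrix of Fox derivatives $\partial r_j/\partial x_i$. The rank of a matrix \emph{modulo} a prime ideal $\mathfrak{q}$ is its rank over the field of fractions of $R/\mathfrak{q}$.

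\begin{lem}\label{divisors}
If $r\in B(k)^m$ and $E(r)$ has rank $m$, then every non-zero minor of $J$ has at most $2dmk^{m+1}$ prime divisors, up to units.
\end{lem}
\begin{proof}
The $m\times m$ minors of $E(r)$ have absolute value at most $k^m$. By Cramer's rule, $W(r)$ has a basis $\psi_1,\ldots,\psi_d$ of integer vectors with $\|\psi_i\|\leq k^m$.

For $0\neq f\in R$, let $\omega_i(f)$ be the difference between the largest and the smallest values of $\psi_i$ on the support of $f$. Put $\omega=\sum_i\omega_i$. Then $\omega(ff')=\omega(f)+\omega(f')$, and $\omega(f)\geq1$ if $f$ is not a unit. The entries of $J$ are supported on images of prefixes of the relators. Hence $\omega_i(\Delta)\leq2mk^{m+1}$ for every non-zero minor $\Delta$.
\end{proof}

\begin{pro}\label{alexander}
For almost all $r$, the $R$-module $R^n/R^mJ$ is torsion-free.
\end{pro}
\begin{proof}
It suffices to prove that $J$ has rank $m$ modulo every prime element $f$ of $R$. Indeed, $fv=aJ$ with $v\in R^n$ and $a\in R^m$ then forces $a\in fR^m$, and so $v\in R^mJ$.

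We may assume that the leading minor of $E(r)$ is non-zero. Then $\bar{x}_{n-1}$ and $\bar{x}_n$ generate a subgroup of rank two in $A$. The ring $R/(\bar{x}_{n-1}-1,\bar{x}_n-1)$ has dimension $d-2$, so no prime element divides both $\bar{x}_{n-1}-1$ and $\bar{x}_n-1$. Put $z=x_n$. Call a prime ideal \emph{admissible} if it is principal, possibly zero, and does not contain $\bar{z}-1$. By the symmetry between $x_{n-1}$ and $x_n$, it suffices to show that for almost all $r$ the matrix $J$ has rank $m$ modulo every admissible ideal.

For $1\leq i\leq m+1$, say that a block has \emph{type} $i$ if it equals $zx_izz$ or $zzx_iz$. Here $x_i\neq z$, because $m+1\leq n-1$. Call two tuples equivalent if one is obtained from the other by exchanging some blocks for the other block of the same type. Such an exchange keeps the words reduced. It preserves their lengths, the matrix $E(r)$, and the image in $A$ of the prefix that precedes any block. Thus $B(k)^m$ is a union of equivalence classes.

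By Lemma~\ref{typical}, we may restrict attention to a class that contains a tuple whose entries all satisfy (a) and (b) of that lemma. Our estimates will be uniform over such classes. A uniformly distributed member of the class is described by independent fair bits $\varepsilon_b\in\{0,1\}$, one for each block $b$ that has a type.

The Fox derivative with respect to $x_i$ of a block of type $i$ has image $\bar{z}$ or $\bar{z}^2$ in $R$. Its derivatives with respect to the generators other than $x_i$ and $z$ vanish. Therefore
\begin{equation}\label{entries}
J_{ji}=c_{ji}+\bar{z}(\bar{z}-1)\sum_b\varepsilon_bg_b\qquad(1\leq j\leq m,\ 1\leq i\leq m+1).
\end{equation}
Here $b$ runs over the blocks of type $i$ in $r_j$, and $g_b\in A$ is the image of the prefix that precedes $b$. The elements $c_{ji}$ and $g_b$ are constant on the class. In particular, the entries in \eqref{entries} are independent random variables.

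Let $\mathfrak{q}$ be an admissible ideal, and let $L$ be the field of fractions of $R/\mathfrak{q}$. We claim that, for large $k$ and every $\alpha\in L$,
\begin{equation}\label{spread}
\operatorname{Prob}(J_{ji}=\alpha\text{ in }L)\leq\eta,\qquad\text{where }\eta=2^{-k^{1/4}}.
\end{equation}
The field $L$ is generated by the image of $A$, and it has transcendence degree at least $d-1\geq1$ over $\Fp$. So some $a\in A$ is transcendental in $L$. Extend the $a$-adic valuation of $\Fp(a)$ to a real valuation of $L$. Its restriction to the image of $A$ defines a non-zero vector $\psi\in\R^n$.

By Lemma~\ref{typical}, the numbers $\psi(g_b)$ span an interval of length at least $(k^{1/3}-2\lambda)\|\psi\|$, and consecutive ones differ by at most $\lambda\|\psi\|$. So they take at least $k^{1/4}$ distinct values when $k$ is large. Choose one block for each value. The corresponding $g_b$ have distinct valuations, so they are linearly independent over $\Fp$ in $L$. Also, $\bar{z}(\bar{z}-1)\neq0$ in $L$. Once all other bits are fixed, at most one assignment of the bits of the chosen blocks gives $J_{ji}=\alpha$. This proves \eqref{spread}.

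Let $J^{(j)}$ be the submatrix of $J$ formed by the first $j$ rows and the first $j+1$ columns. Let $\mathcal{E}_j$ be the event that $J^{(j)}$ has rank $j$ modulo every admissible ideal. The event $\mathcal{E}_0$ always holds. For $1\leq j\leq m$, condition on the first $j-1$ rows of the entries in \eqref{entries}, and suppose that $\mathcal{E}_{j-1}$ holds. Let $\Delta$ be the determinant of the first $j$ columns of $J^{(j)}$.

The zero ideal is admissible, so some entry in the last row of this determinant has a non-zero cofactor. By \eqref{spread}, the probability that $\Delta=0$ is at most $\eta$.

Now condition also on $J_{j1},\ldots,J_{jj}$, and suppose that $\Delta\neq0$. The rank of $J^{(j)}$ can drop only modulo the prime divisors of $\Delta$. These are already determined, while $J_{j,j+1}$ is still random. Let $f$ be such a divisor with $(f)$ admissible. Modulo $f$, the rows of $J^{(j-1)}$ are independent, and $(J_{j1},\ldots,J_{jj})$ is a unique linear combination of them. The rank of $J^{(j)}$ drops only if $J_{j,j+1}$ equals the same combination of $J_{1,j+1},\ldots,J_{j-1,j+1}$. By \eqref{spread}, this has probability at most $\eta$. Using Lemma~\ref{divisors}, we obtain
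\[\operatorname{Prob}(\mathcal{E}_{j-1}\setminus\mathcal{E}_j)\leq(1+2dmk^{m+1})\,\eta.\]
The right-hand side tends to $0$. Hence $\mathcal{E}_m$ holds with probability tending to one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{embedding}]
For almost all $r$, the matrix $E(r)$ has rank $m$ and the conclusions of Propositions~\ref{sharp-generic} and \ref{alexander} hold. Take such an $r$. Put $G=G_r$, and let $p$, $A$, $R$ and $J$ be as above.

By the choice of $p$, the relators are linearly independent modulo $\Phi(\widehat{F}_p)$. So they form part of a basis of $\widehat{F}_p$, and $\widehat{G}_p$ is a free pro-$p$ group of rank $n-m$.

Let $M$ be the kernel of $G\to A$. It lies in the kernel of every homomorphism $G\to\Z$. Hence $M$ is free by Lemma~\ref{sharp-free}.

The cover of the presentation complex that corresponds to $M$ has the following cellular chain complex over $\Fp$:
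\[R^m\xrightarrow{\ J\ }R^n\longrightarrow R.\]
Its first homology is $M/M^p[M,M]$. This is a submodule of $R^n/R^mJ$, so it is torsion-free. By Proposition~\ref{criterion}, $G$ embeds in $\widehat{G}_p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{threshold}]
A free pro-$p$ group of rank $d$ embeds in the ring $\Z_p\langle\!\langle X_1,\ldots,X_d\rangle\!\rangle$ of non-commuting power series, with its $i$-th generator sent to $1+X_i$. Its images modulo the powers of the ideal $(X_1,\ldots,X_d)$ are torsion-free nilpotent, and they separate its elements. So the case $m\leq n-2$ follows from Theorem~\ref{embedding}.

Let $m\geq n-1$. For almost all $r$, the matrix $E(r)$ has rank at least $n-1$, so the first Betti number of $G_r$ is at most one. Then every torsion-free nilpotent quotient of $G_r$ is cyclic, and $[x_1,x_2]$ is trivial in all of them. On the other hand, for almost all $r$ the cyclically reduced relators are long and satisfy $C'(1/6)$ (see \cite{AO}). By Greendlinger's lemma, $[x_1,x_2]\neq1$ in $G_r$.
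\end{proof}

\begin{proof}[Proof of Corollary~\ref{order}]
Finitely generated torsion-free nilpotent groups are bi-orderable, and by Theorem~\ref{gruenberg} they are residually finite-$q$ for every prime $q$. Both properties pass to subgroups of Cartesian products. Now apply Theorem~\ref{threshold}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{parafree}]
$(i)$ The abelianization of a parafree group is torsion-free. For the converse, we may assume that $E(r)$ has rank $m$ and that $G_r$ is residually nilpotent. Then the presentation complex has trivial second integral homology, and so $H_2(G_r,\Z)=0$. If the abelianization of $G_r$ is torsion-free, there is a homomorphism from the free group of rank $n-m$ to $G_r$ that induces an isomorphism of abelianizations. By Stallings' theorem \cite{Stallings}, it induces isomorphisms of all lower central quotients. Hence $G_r$ is parafree.

$(ii)$ A negligible subset of $F$ has annular density zero, because the sphere of radius $k$ makes up a proportion of $B(k)$ that is bounded away from zero. By $(i)$, the set in question differs by a negligible set from the set of words whose exponent sums have greatest common divisor one. The latter set has annular density $1/\zeta(n)$ by \cite{KRSS}.
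\end{proof}

\begin{thebibliography}{99}

\bibitem{Agol} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).

\bibitem{AO} G. N. Arzhantseva and A. Yu. Ol'shanskii, \emph{The class of groups all of whose subgroups with lesser number of generators are free is generic}, Math. Notes 59 (1996).

\bibitem{Baumslag} G. Baumslag, \emph{Groups with the same lower central sequence as a relatively free group. I}, Trans. Amer. Math. Soc. 129 (1967).

\bibitem{BC} G. Baumslag and S. Cleary, \emph{Parafree one-relator groups}, J. Group Theory 9 (2006).

\bibitem{Billingsley} P. Billingsley, \emph{Convergence of probability measures}, 2nd ed., Wiley, 1999.

\bibitem{Brown} K. S. Brown, \emph{Trees, valuations, and the Bieri--Neumann--Strebel invariant}, Invent. Math. 90 (1987).

\bibitem{CGW} I. M. Chiswell, A. M. W. Glass and J. S. Wilson, \emph{Residual nilpotence and ordering in one-relator groups and knot groups}, Math. Proc. Cambridge Philos. Soc. 158 (2015).

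\bibitem{CHM} M. Cranston, P. Hsu and P. March, \emph{Smoothness of the convex hull of planar Brownian motion}, Ann. Probab. 17 (1989).

\bibitem{DT} N. M. Dunfield and D. P. Thurston, \emph{A random tunnel number one $3$-manifold does not fiber over the circle}, Geom. Topol. 10 (2006).

\bibitem{Ekedahl} T. Ekedahl, \emph{An infinite version of the Chinese remainder theorem}, Comment. Math. Univ. St. Paul. 40 (1991).

\bibitem{Gruenberg} K. W. Gruenberg, \emph{Residual properties of infinite soluble groups}, Proc. London Math. Soc. (3) 7 (1957).

\bibitem{JM} A. Jaikin-Zapirain and I. Morales, \emph{Parafree graphs of groups with cyclic edge subgroups}, Kyoto J. Math. 64 (2024).

\bibitem{KDB} D. Kahrobaei, A. F. Douglas and K. Bencs\'ath, \emph{Some residually solvable one-relator groups}, Irish Math. Soc. Bull. 65 (2010).

\bibitem{KRSS} I. Kapovich, I. Rivin, P. Schupp and V. Shpilrain, \emph{Densities in free groups and $\Z^k$, visible points and test elements}, Math. Res. Lett. 14 (2007).

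\bibitem{KKW} D. Kielak, R. Kropholler and G. Wilkes, \emph{$\ell^2$-Betti numbers and coherence of random groups}, J. London Math. Soc. 106 (2022).

\bibitem{Magnus} W. Magnus, \emph{Beziehungen zwischen Gruppen und Idealen in einem speziellen Ring}, Math. Ann. 111 (1935).

\bibitem{OAI} OpenAI, \emph{Virtual compact specialness of hyperbolic one-relator groups}, preprint (2026), github.com/openai/math.

\bibitem{Poonen} B. Poonen, \emph{Bertini theorems over finite fields}, Ann. of Math. 160 (2004).

\bibitem{RZ} L. Ribes and P. Zalesskii, \emph{Profinite groups}, 2nd ed., Springer, 2010.

\bibitem{SS} M. Sapir and I. \v{S}pakulov\'a, \emph{Almost all one-relator groups with at least three generators are residually finite}, J. Eur. Math. Soc. 13 (2011).

\bibitem{ST} I. Snopce and S. Tanushevski, \emph{Asymptotic density of test elements in free groups and surface groups}, arXiv preprint (2015).

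\bibitem{Stallings} J. Stallings, \emph{Homology and central series of groups}, J. Algebra 2 (1965).

\bibitem{Wise} D. T. Wise, \emph{Cubulating small cancellation groups}, Geom. Funct. Anal. 14 (2004).

\end{thebibliography}

\end{document}
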